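\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,latexsym}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\qed}{\hfill\ensuremath{\Box}}
\newenvironment{proof}{\noindent{\bf Proof:}\hspace{1mm}}{\hfill$\Box$\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1:}\hspace{1mm}}{\hfill$\Box$\medskip}
\def\BBE{\mathbb{E}}
\def\BBP{\mathbb{P}}

\title{\vspace{-0.7cm}Haj\'os' conjecture for triangle-free graphs\\ of large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Write $\chi(G)$ for the chromatic number of a graph $G$, and $\sigma(G)$ for the largest $t$ such that $G$ contains a subdivision of $K_t$. Haj\'os conjectured that $\sigma(G)\ge\chi(G)$. This fails for almost all graphs, and it fails for some $K_4$-free graphs. K\"uhn and Osthus proved it for graphs of girth at least $27$, and Thomassen asked whether it holds for triangle-free graphs. We prove that it holds for every triangle-free graph whose chromatic number exceeds an absolute constant. The proof has two main ingredients: a sublinear coloring bound for triangle-free graphs of polynomial order with no $K_t$-subdivision, and a structure theorem for $(t-1)$-connected graphs with no $K_t$-subdivision.
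\end{abstract}

\section{Introduction}

A {\em $K_t$-subdivision} consists of $t$ branch vertices and internally disjoint paths joining all pairs of them. Let $\sigma(G)$ be the largest $t$ for which a graph $G$ contains one. Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS} showed that average degree $d$ forces $\sigma(G)=\Omega(\sqrt d)$, and complete bipartite graphs show that this is tight. More is true for locally sparse graphs. Liu and Montgomery \cite{LM} obtained $\sigma(G)=\Omega(d)$ for $C_4$-free graphs, and Im, Kim, Kim and Liu \cite{IKKL} bounded $\sigma(G)$ in terms of the order of the smallest dense subgraph.

Haj\'os conjectured that $\sigma(G)$ is always at least the chromatic number $\chi(G)$. This is true when $\chi(G)\le4$ by a theorem of Dirac \cite{Di}, but Catlin \cite{Ca} found counterexamples for each $\chi(G)\ge7$. The extent of the failure is now well understood. Erd\H{o}s and Fajtlowicz \cite{EF} showed that $\chi(G)/\sigma(G)=\Omega(\sqrt n/\log n)$ for almost all $n$-vertex graphs, and Fox, Lee and Sudakov \cite{FLS} proved a matching upper bound for all graphs. Their conjecture that $\sigma(G)<t$ implies $\chi(G)=O(t^2/\log t)$ was recently confirmed by Liu and Luo \cite{LL}.

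Much less is known about when the conjecture is true. K\"uhn and Osthus verified it for graphs of girth at least $186$ in \cite{KO1}, and of girth at least $27$ in \cite{KO2}. The question whether it is enough to forbid triangles goes back to Thomassen \cite{Th}. The results of K\"uhn and Osthus use only the minimum degree, and complete bipartite graphs show that no such argument can work for triangle-free graphs. Our main theorem answers the question for all but finitely many values of the chromatic number.

\begin{theorem}\label{main}
There is an absolute constant $t_0$ such that every triangle-free graph $G$ with $\chi(G)\ge t_0$ satisfies $\sigma(G)\ge\chi(G)$.
\end{theorem}

The triangle cannot be replaced by a larger clique. Spencer \cite{Sp} constructed $K_4$-free graphs on $n$ vertices with chromatic number at least $n^{3/5-o(1)}$. By Tur\'an's theorem, about a third or more of the pairs of branch vertices of a large clique subdivision in such a graph are nonadjacent. Each such pair needs a further vertex, so $\sigma(G)=O(\sqrt n)$. Also, the bound in Theorem \ref{main} is within a factor of $2$ of the best possible. Indeed, Dvo\v{r}\'ak and Kawarabayashi \cite{DK} found triangle-free graphs of tree-width $w$ and chromatic number $\lceil (w+3)/2\rceil$, and these have $\sigma(G)\le 2\chi(G)-2$.

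Theorem \ref{main} also gives a clique minor of order $\chi(G)$. That weaker statement, Hadwiger's conjecture for triangle-free graphs, is discussed as an open problem in \cite{BFSSZ}, where a sublinear bound is proved under a restriction on the maximum degree. Delcourt and Postle \cite{DP} proved it up to a constant factor.

We derive Theorem \ref{main} from two other results. The first shows that for graphs of polynomial order there is room to spare.

\begin{theorem}\label{small}
Fix $C,\varepsilon>0$ and let $t$ be sufficiently large. Let $G$ be a triangle-free graph with at most $t^C$ vertices and $\sigma(G)<t$. If every vertex has a list of at least $\varepsilon t$ colors from $\{1,\dots,t\}$, then $G$ has a proper coloring from these lists which uses at most $t/(\log t)^{1/5}$ colors in total.
\end{theorem}

Kim's Ramsey graphs \cite{Ki} on $\Theta(t^2)$ vertices show that the exponent $1/5$ cannot be raised above $1/2$.

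The second result does not involve triangles. A {\em fan} from a vertex $z$ to a set $T_0$ not containing $z$ is a system of paths, one from $z$ to each vertex of $T_0$, which are disjoint apart from $z$. Call a graph {\em $t$-rooted} if it has a set $T_0$ of $t-1$ vertices to which every other vertex has a fan. For example, every $(t-1)$-connected graph is $t$-rooted.

Suppose that $S\subset V(G)$ and that $V(G)\setminus S$ is partitioned into {\em levels} $V_0,V_1,\dots$, some of which may be empty. Put $U_i=S\cup V_i\cup V_{i+1}\cup\cdots$. For $v\in V_i$, let $R(v)$ be the set of vertices of $U_i$ which are equal to $v$, are adjacent to $v$, or have a common neighbor with $v$ in $V_0\cup\dots\cup V_i$.

\begin{theorem}\label{structure}
There is an absolute constant $C$ such that the following holds for all large $t$. Let $G$ be a $t$-rooted graph with $\sigma(G)<t$, and let $S$ be a set of fewer than $t$ vertices. Then $V(G)\setminus S$ can be partitioned into levels, and each level into {\em clusters} of size at most $t^C$, so that for all $i$ and all $v\in V_i$,
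\begin{enumerate}
\item[(a)] $|R(v)\cap U_{i+2}|\le t-1$, and
\item[(b)] $R(v)\cap(V_i\cup V_{i+1})$ meets at most $C$ clusters.
\end{enumerate}
\end{theorem}

The closest earlier results are the quasi-tree-partitions of Liu and Luo \cite{LL}, who built on work of Liu and Wood (see \cite{LW}). They also obtain levels in which each vertex has fewer than $t$ neighbors two or more levels above it, and they also reduce coloring to graphs of polynomial order. Their reduction loses a constant factor and an additive term of order $t^2/\log t$, whereas we cannot afford to lose a single color.

\medskip
\noindent{\bf Notation.} We write $[m]=\{1,\dots,m\}$. For a vertex set $X$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$, let $N[X]=X\cup N(X)$, and let $\alpha(X)$ be the independence number of $G[X]$. Given vertex weights $y$, the total weight of $X$ is $y(X)$. A {\em separation} is a pair $(A,B)$ with $A\cup B=V(G)$ and no edges between $A\setminus B$ and $B\setminus A$. Its {\em order} is $|A\cap B|$. Throughout, $t$ is large, logarithms are natural, and $\lambda=\lceil\log t\rceil$. We ignore rounding where it is immaterial.

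\section{Deducing Theorem \ref{main} from Theorems \ref{small} and \ref{structure}}

We prove the following stronger statement for large $t$.

\medskip
\noindent{\em If $G$ is triangle-free, $\sigma(G)<t$ and $|S|\le t-2$, then every proper coloring of $G[S]$ with colors from $[t-1]$ extends to a proper coloring of $G$ with colors from $[t-1]$.}
\medskip

Take a counterexample with as few vertices as possible. It has at least $t$ vertices, so we may choose $T_0\supset S$ of size $t-1$. Suppose some $z\notin T_0$ has no fan to $T_0$. By Menger's theorem, $z$ lies in a set $X$ which is disjoint from $T_0$ and has $|N(X)|\le t-2$. By minimality the coloring extends to $G-X$. Since $N[X]$ misses a vertex of $T_0$, minimality also extends the resulting coloring of $N(X)$ to $N[X]$. This colors $G$, a contradiction. Hence $G$ is $t$-rooted, and we fix the levels and clusters given by Theorem \ref{structure}.

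We will color the levels from the top down. The difficulty is that a vertex may have $t-1$ neighbors far above it. To make these neighbors repeat colors, we give vertices an additional piece of data, called a slot. The device is inspired by the coloring of graphs of bounded tree-width in \cite{DK}.

Let $m=t-2$. For an absolute constant $D$, there is a graph $\Gamma$ on $[m]$ with maximum degree less than $D$ such that
\begin{equation}\label{gamma}
|N_\Gamma(X)|\ge\min\big(4|X|,\,(m-|X|)/2\big)\quad\text{for all }X\subset[m].
\end{equation}
To obtain it, take a bounded degree expander on $[m]$ in which $|N(X)|\ge\gamma\min(|X|,m-|X|)$ for a constant $\gamma>0$ (see \cite{HLW}), and join all pairs at distance at most $\lceil4/\gamma\rceil$.

We may assume that color $t-1$ does not appear on $S$. Put $r=\lfloor m/(20D)\rfloor$, and call the $r$ colors of $[m]$ which appear least often on $S$ {\em special}. The set $S_0$ of vertices of $S$ with special colors has size at most $r$. Let $I$ be the set of vertices outside $S$ with more than $r/2$ neighbors in $S_0$. Any two of them have a common neighbor, so $I$ is independent. We give color $t-1$ to $I$ and to no other vertex.

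A {\em label} is a pair $(s,c)\in[m]^2$ such that $s$ is not special and $s\in N_\Gamma[c]$. We call $s$ its {\em slot} and $c$ its color. A vertex of $S\setminus S_0$ with color $c$ gets the label $(c,c)$. We will label all vertices outside $S\cup I$ so that the coloring is proper and the following holds for every $j$.
\begin{itemize}
\item[$(*)$] If two labeled vertices of $U_{j+2}$ have a common neighbor in $V_j$ and have the same slot, then they have the same color.
\end{itemize}
The labels are the edges of a bipartite graph of maximum degree at most $D$ between slots and colors. By K\H{o}nig's theorem they split into $D$ matchings. We will use at most $Dt/(\log t)^{1/5}$ labels on each cluster.

Suppose the levels above $V_i$ have been labeled, and let $v\in V_i\setminus I$. Let $B\subset[m]$ be the set of colors other than $t-1$ on $N(v)\cap U_{i+2}$, and put $X=[m]\setminus B$. By $(*)$, the labeled vertices of $N(v)\cap U_{i+2}$ carry at most $m-r$ colors. Also $v$ has at most $r/2$ neighbors in $S_0$. Thus $|X|\ge r/2$. Let $A$ be the set of labeled vertices of $R(v)\cap U_{i+2}$ not adjacent to $v$. By (a),
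\[|A|\le t-1-|B|=|X|+1.\]
Call a label $(s,c)$ {\em available} for $v$ if $c\in X$ and every vertex of $A$ with slot $s$ has color $c$.

We claim that at least $r-1$ labels are available. If $|B|\ge4r$, then $|N_\Gamma[X]|\ge|X|+2r$ by (\ref{gamma}). So at least $r-1$ elements of $N_\Gamma[X]$ are neither special nor used as slots on $A$, and each is the slot of an available label. If $|B|<4r$, then at least $m-r-4Dr-t/2\ge r$ non-special elements $s$ lie outside $N_\Gamma[B]$ and are used as a slot at most once on $A$. If such an $s$ is used once, the label in which it is used is available. Otherwise $(s,s)$ is available. This proves the claim.

Assign to $v$ a matching which contains at least $(r-1)/D$ of its available labels. This divides the uncolored vertices of each cluster of $V_i$ into $D$ parts. We label these parts one at a time. When we reach the part containing $v$, the labeled vertices of $R(v)\cap(V_i\cup V_{i+1})$ carry $o(t)$ labels, by (b). Discard the available labels of $v$ which share a slot or a color with one of these. At least $t/(50D^2)$ labels in the matching of $v$ remain. Labels in one matching are determined by their colors. So Theorem \ref{small} labels the part from the remaining lists, with a proper coloring and at most $t/(\log t)^{1/5}$ labels.

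By construction, no vertex gets the color of a previously colored neighbor. To check $(*)$, note first that it holds for pairs in $S$. Consider any other pair $v,w$ as in $(*)$, where $v\in V_i$ is labeled no earlier than $w$. Then $w\in R(v)$, and $w$ is not adjacent to $v$ because $G$ is triangle-free. If $w\in U_{i+2}$, then $w\in A$ and the colors agree by availability. If $w\in V_i\cup V_{i+1}$, then $w$ must be in the same part as $v$, since otherwise its slot was discarded. The two labels then lie in one matching, so they are equal. Thus all of $G$ can be colored, a contradiction. \qed

\section{Tools and the idea of the proof}

We first list the results that we quote, then prove some general lemmas, and finally explain how they fit together.

\begin{theorem}\label{BTKS}{\bf(\cite{BT,KS})}
A graph with $n\ge1$ vertices and no $K_t$-subdivision has at most $256t^2n$ edges.
\end{theorem}

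\begin{theorem}\label{AKS}{\bf(Ajtai--Koml\'os--Szemer\'edi \cite{AKS})}
A triangle-free graph with $n$ vertices and average degree at most $d$, where $d\ge2$, has an independent set of size $\Omega(n\log d/d)$.
\end{theorem}

We also use the elementary facts that an $n$-vertex triangle-free graph has independence number at least $\sqrt n/2$ and chromatic number $O(\sqrt n)$.

\begin{theorem}\label{Hax}{\bf(Haxell \cite{Ha})}
If the vertices of a graph of maximum degree at most $\Delta$, where $\Delta\ge1$, are partitioned into sets of size at least $2\Delta$, then some independent set meets all of these sets.
\end{theorem}

The {\em branch sets} of a $K_h$-minor are $h$ disjoint connected vertex sets, every two of which are joined by an edge.

\begin{theorem}\label{RS}{\bf(Robertson--Seymour \cite[(5.4)]{RS})}
Let $T\subset V(G)$, and fix a $K_h$-minor in $G$ with $h\ge3|T|/2$. Suppose there is no separation $(A,B)$ of order less than $|T|$ such that $T\subset A$ and $A$ is disjoint from some branch set. Then for every partition $T=T_1\cup\dots\cup T_p$ into nonempty sets there are disjoint connected subgraphs $H_1,\dots,H_p$ with $V(H_i)\cap T=T_i$.
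\end{theorem}

The next theorem is the usual consequence of applying the separator theorem of \cite{AST} recursively.

\begin{theorem}\label{AST}{\bf(Alon--Seymour--Thomas)}
For every $s\ge1$, one can delete $O(h^{3/2}n/\sqrt s)$ vertices from an $n$-vertex graph with no $K_h$-minor so that all remaining components have at most $s$ vertices.
\end{theorem}

\begin{theorem}\label{BF}{\bf(Beck--Fiala \cite{BF})}
Let $M$ be a zero-one matrix with at most $d$ ones in each column. For every real vector $x$ there is an integer vector $z$ with $\|x-z\|_\infty<1$ and $\|Mx-Mz\|_\infty\le d$.
\end{theorem}

The next three lemmas are weighted versions of familiar expander arguments; see \cite{KS,LM,IKKL}, and \cite{BM} for decompositions into overlapping expanders. In these lemmas $G=(V,E)$ has at most $t^C$ vertices for a fixed $C$, on which implicit constants may depend, and carries weights $y:V\to[1/t,1]$. For $0<\rho\le1$, we call $G$ a {\em $\rho$-expander} if $y(N(X))\ge\rho y(X)$ whenever $y(X)\le y(V)/2$.

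\begin{lemma}\label{paths}
Let $G$ be a $\rho$-expander, let $W\subset V$ be nonempty, and let $s\ge2y(W)/\rho$. Any two subsets of $V\setminus W$ of weight at least $s$ are joined by a path in $G-W$ of length $O(\rho^{-1}\log(2y(V)/s))$.
\end{lemma}
\begin{proof}
The ball in $G-W$ around either set grows in weight by a factor of at least $1+\rho/2$ per step until its weight exceeds $y(V)/2$. The two balls then intersect.
\end{proof}

\begin{lemma}\label{pieces}
There is a family of vertex sets, called {\em pieces}, such that every vertex and every edge lies in a piece, every piece induces a $\lambda^{-2}$-expander, and $\sum_Py(P)\le(1+O(1/\lambda))y(V)$.
\end{lemma}
\begin{proof}
Let $\rho=\lambda^{-2}$ and start with the single piece $V$. Suppose a piece $P$ of weight $p$ contains a set $X$ of weight $x\le p/2$ with $y(N(X)\cap P)<\rho x$. Replace $P$ by its proper subsets $N[X]\cap P$ and $P\setminus X$. All vertices and edges remain covered. Since $(1+\rho)^{1+2\rho}\le2^{2\rho}$, we have
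\[((1+\rho)x)^{1+2\rho}+(p-x)^{1+2\rho}\le xp^{2\rho}+(p-x)p^{2\rho}=p^{1+2\rho}.\]
So when the process stops, $\sum y(P)\le t^{2\rho}\sum y(P)^{1+2\rho}\le(t\,y(V))^{2\rho}y(V)$, which gives the bound.
\end{proof}

Let $P^\circ$ be the set of vertices which lie in the piece $P$ and in no other piece. All their neighbors lie in $P$. Hence there are no edges between different sets $P^\circ$. Note also that $\sum_Py(P\setminus P^\circ)=O(y(V)/\lambda)$.

A {\em bush} is a tree of depth two in which the root has $5t$ children, and the leaves attached to each child have total weight at least $\lambda^7$. A {\em packing} is a family of bushes with distinct roots in which no vertex is a non-root vertex of two bushes. The root of one bush is allowed to lie in another.

\begin{lemma}\label{bush}
A $\lambda^{-2}$-expander with a packing of $2t$ bushes contains a $K_t$-subdivision.
\end{lemma}
\begin{proof}
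Let $\rho=\lambda^{-2}$, and let $W_0$ be the set of all roots and children. Call a path between two roots {\em admissible} if it has at most $\lambda^4$ vertices, leaves each end through one of its children which is not a root, and has no further vertices in $W_0$. Take a maximal collection of internally disjoint admissible paths joining distinct pairs. Let $W$ consist of $W_0$ and these paths. Then $y(W)\le3t^2\lambda^4$. Put $s=6t^2\lambda^6$, and note that $y(V)\ge10t^2\lambda^7\ge4s$.

Let $X\subset V\setminus W$ be maximal subject to $y(X)\le y(V)/2$ and $y(N(X)\setminus W)\le\rho y(X)/2$. Expansion gives $y(X)\le2y(W)/\rho\le s$. By maximality, every nonempty set $Y$ of weight at most $s$ in $G-W-X$ has a neighborhood of weight more than $\rho y(Y)/2$ in that graph. So every vertex outside $W\cup X$ reaches a set of weight at least $s$ in $O(\lambda^3)$ steps. By Lemma \ref{paths}, any two such vertices are joined by a path of length $O(\lambda^3)$ in $G-W$.

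Each root has at least $t$ children which are neither roots nor on our paths. Their leaves have weight at least $t\lambda^7$. As $y(W\cup X)<t^2\lambda^7$, at least $t$ roots have such a leaf outside $W\cup X$. Any two of these roots can be joined by an admissible path internally disjoint from the collection. By maximality they are all joined already.
\end{proof}

To find bushes we use the fact that independent sets expand, unless there is a large one.

\begin{lemma}\label{hall}
Let $H$ be a graph and $D$ a positive integer. Deleting at most $(D+1)\alpha(H)$ vertices leaves a graph $H'$ with the following property. For every independent set $J$ of $H'$ and every vertex $z\notin J$, the vertices of $J$ can be given disjoint sets of $D$ neighbors each in $H'-z$.
\end{lemma}
\begin{proof}
Let $I$ be maximal among the independent sets with $|N(I)|\le D|I|$, and put $H'=H-N[I]$. Every nonempty independent set $J$ of $H'$ has more than $D|J|$ neighbors in $H'$. Now apply Hall's theorem.
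\end{proof}

In a triangle-free graph neighborhoods are independent. So any vertex with $5t$ neighbors in $H'$ is the root of a tree with $5t$ children and $D$ leaves per child, whose non-root vertices lie in $H'$.

The last two lemmas apply to sets of arbitrary size. The first turns a bound on a weighted average into a bound at every vertex. It is a form of the standard fixed point argument for the existence of equilibrium prices.

\begin{lemma}\label{fixed}
Let $V$ be a finite set and $K>1$. Suppose that for each $\ell:V\to[0,\infty)$ we are given $b_\ell:V\to[0,\infty)$ with
\[\sum_vK^{\ell(v)}b_\ell(v)\le\frac12\sum_vK^{\ell(v)}.\]
Then there are a function $\ell^*:V\to[0,\infty)$ and a random function $\ell$, taking finitely many values, such that $\|\ell-\ell^*\|_\infty<0.1$ always and $\BBE[b_\ell(v)]\le1$ for every $v$.
\end{lemma}
\begin{proof}
Choose $0<\delta<0.1$ with $K^{2\delta}\le3/2$, and $\Lambda>0$ with $K^\Lambda>3|V|$. Cover the cube $[0,\Lambda]^V$ by finitely many open sup-norm balls of radius $\delta$, with centers $\ell_j$ in the cube. Let $(\phi_j)$ be a subordinate partition of unity and put $g_x=\sum_j\phi_j(x)b_{\ell_j}$. Then
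\[\sum_vK^{x(v)}g_x(v)\le\frac34\sum_vK^{x(v)}.\]
Map $x$ to $x+g_x-1$, with each coordinate truncated to $[0,\Lambda]$. By Brouwer's theorem this map has a fixed point $x$. There, $g_x(v)\ge1$ if $x(v)>0$, and $g_x(v)\le1$ if $x(v)<\Lambda$. So $\Sigma=\sum_{x(v)>0}K^{x(v)}$ satisfies $\Sigma\le\frac34(\Sigma+|V|)$, that is, $\Sigma\le3|V|$. Hence every coordinate of $x$ is less than $\Lambda$. Take $\ell^*=x$, and let $\ell=\ell_j$ with probability $\phi_j(x)$.
\end{proof}

The second turns a random partition into a single partition which is good everywhere. The local lemma is used for a similar purpose in \cite{KL,BY}. Say that a set {\em splits} $E$ if it meets $E$ without containing it.

\begin{lemma}\label{round}
Fix a positive integer $a$. Consider a random partition of a finite set $V$ into parts of size at most $t^a$, and a family $\mathcal E$ of nonempty subsets of $V$ with no element in more than $t^a$ of them. Suppose that for each $E\in\mathcal E$ the expected number of parts splitting $E$ is at most $2/t$. Then $V$ has a partition into parts of size at most $t^a$ such that each $E\in\mathcal E$ meets at most $4a+2$ parts.
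\end{lemma}
\begin{proof}
Add all singletons to $\mathcal E$. Each possible part $X$ meets at most $d=2t^{2a}$ members of $\mathcal E$. Apply Theorem \ref{BF} to the numbers $td\cdot\BBP(X\text{ is a part})$, with two rows for each $E$: one for the sets containing $E$ and one for the sets splitting it. We obtain a multiset of sets in which each $E$ is contained in between $(t-3)d$ and $(t+1)d$ sets, and is split by at most $3d$ sets.

Order these sets by independent uniform real numbers, and assign each element to the first set containing it. Let $j=4a+2$. If $E$ meets more than $j$ of the resulting parts, then the first $j$ sets which meet $E$ all split it. This event has probability at most $p=(3/(t-3))^j$. It depends only on the numbers given to the sets meeting $E$, so it is independent of all but at most $(t+4)d^2$ of the other events. Since $ep((t+4)d^2+1)<1$, the Lov\'asz local lemma shows that all the events can be avoided.
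\end{proof}

\subsection{Outline of the proof}

For Theorem \ref{small}, we first find an independent set containing an $\Omega(\lambda^{1/4}/t)$ fraction of the vertices. We do this directly for graphs with at most $t^2\lambda^9$ vertices, and use bushes to reduce to that case. Removing such sets greedily would cost an extra factor of $\lambda$, which is too much. Instead we show that the same bound essentially holds for all vertex weights. The key point is that few vertices can have many neighbors in a much smaller set. With suitable weights, $o(t)$ colors then shrink all the difficult parts of the graph at once, and the rest is easy to color.

For Theorem \ref{structure}, we show that a $t$-rooted graph with no $K_t$-subdivision has no $K_{t^{35}}$-minor. It therefore has small separators. For any tentative choice of levels, this lets us achieve (a) and (b) after ignoring a set of small weight, where weights grow exponentially with the level. Lemmas \ref{fixed} and \ref{round} remove the exceptional set.

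\section{Proof of Theorem \ref{small}}

In this section $G$ is triangle-free, has $n\le t^C$ vertices, and satisfies $\sigma(G)<t$. These assumptions pass to subgraphs. Implicit constants may depend on $C$ and $\varepsilon$. Put
\[n_0=t^2\lambda^9,\qquad k=t/\lambda^{1/4},\qquad \kappa=t/\lambda^3,\qquad Q=\lambda^{100}.\]

\begin{lemma}\label{tiny}
If $n\le n_0$, then $\alpha(G)\ge n/k$.
\end{lemma}
\begin{proof}
Suppose not, and let $\eta=1/\log\lambda$. Choose a nonempty induced subgraph $H$, with $p$ vertices and independence number $a$, which minimizes $a/p^{1-\eta}$. Then $\sqrt p/2\le a<(p/k)(n/p)^\eta$. This gives $(n/p)^{1/2-\eta}<2\sqrt n/k\le2\lambda^{19/4}$, so $n/p\le\lambda^{10}$. Consequently $a=O(p/k)$ and $a=\Omega(k)$.

By the choice of $H$, any $xp$ of its vertices contain an independent set of size at least $x^{1-\eta}a\ge xa$. If $I$ is independent, applying this to $H-N[I]$ gives
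\begin{equation}\label{indep}
|N_H[I]|\ge|I|p/a=\Omega(k|I|).
\end{equation}
If $|X|=xp\le p/2$ and $|N_H(X)|=bp$, applying it to $X$ and $H-N[X]$ gives $1\ge x^{1-\eta}+1-x-b$. Thus $b\ge(2^\eta-1)x$, and $H$ is an $(\eta/2)$-expander with unit weights.

The maximum degree of $H$ is at most $a$, so Theorem \ref{AKS} gives $a^2=\Omega(p\lambda)$. Hence $p=\Omega(t^2\lambda^{1/2})$. The same theorem and $a=O(p/k)$ show that every induced subgraph of $H$ on at least $p/2$ vertices has a vertex of degree at least $s=t\lambda^{1/3}$. Since $2t(s+1)<p/2$, we can greedily find $2t$ disjoint stars with $s$ leaves each.

Take a maximal collection of internally disjoint paths which join distinct pairs of centers, have no center as an internal vertex, and have at most $\eta^{-3}$ vertices each. Let $W$ consist of these paths and all centers, so $|W|\le3t^2\eta^{-3}$. As $2|W|/s<t$, at least $t$ stars have at least half of their leaves outside $W$. Let $I$ be the set of these leaves for one such star. By (\ref{indep}), $|N_H[I]\setminus W|=\Omega(t^2\lambda^{1/12})$, which exceeds both $4|W|/\eta$ and $t^2$. By Lemma \ref{paths}, the centers of any two such stars are joined by a path of length $O(\eta^{-2})$ whose interior avoids $W$. By maximality they are all joined already, contradicting $\sigma(G)<t$.
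\end{proof}

\begin{lemma}\label{three}
The graph $G$ contains one of the following:
\begin{enumerate}
\item[(i)] an independent set of size at least $n/\lambda^8$;
\item[(ii)] at least $n/3$ vertices of degree at most $100t$;
\item[(iii)] an induced subgraph on at least $n/3$ vertices whose components have size at most $n_0$.
\end{enumerate}
In particular, $\alpha(G)\ge n/(3k)$.
\end{lemma}
\begin{proof}
Suppose (i) fails, and apply Lemma \ref{pieces} with unit weights. Let $P$ be a piece with $|P|>n_0$. Take a maximal packing in $G[P]$ of bushes with exactly $\lambda^7$ leaves per child. By Lemma \ref{bush} it has fewer than $2t$ members, so it covers $O(|P|/\lambda^2)$ vertices. Remove these from $P^\circ$ and apply Lemma \ref{hall} with $D=\lambda^7$ to obtain $H'$.

By maximality, every vertex of $P$ other than a root has fewer than $5t$ neighbors in $H'$. Hence the degrees in $G$ of the vertices of $H'$ sum to at most $7t|P|$. So the number of vertices of $P^\circ$ with degree above $100t$ is at most
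\[0.07|P|+O(|P|/\lambda^2)+2\lambda^7\alpha(P^\circ).\]
Now $\sum\alpha(P^\circ)\le\alpha(G)<n/\lambda^8$, and only $o(n)$ vertices lie in no set $P^\circ$. Thus all but $(0.07+o(1))n$ vertices have degree at most $100t$ or lie in a set $P^\circ$ with $|P|\le n_0$. This gives (ii) or (iii). The last assertion follows from Theorem \ref{AKS} in case (ii), and from Lemma \ref{tiny} in case (iii).
\end{proof}

The next lemma will control edges between vertices of very different weights. Its second half uses dependent random choice to find paths of length four, in the spirit of \cite{FLS}.

\begin{lemma}\label{far}
If $A,B\subset V(G)$ are disjoint and every vertex of $B$ has at least $t/\lambda$ neighbors in $A$, then $|B|\le Q|A|+\kappa\,\alpha(B)$.
\end{lemma}
\begin{proof}
Suppose not. We may assume that $V(G)=A\cup B$ and that every vertex of $B$ has exactly $d=t/\lambda$ neighbors in $A$. Apply Lemma \ref{pieces} with weight $1$ on $A$ and $1/Q$ on $B$. The total weight is at most $2|B|/Q$, so
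\[\sum_P|A\cap P|\le2|B|/Q,\qquad\sum_P|B\cap P^\circ|\ge|B|/2,\qquad\sum_P\alpha(B\cap P^\circ)<|B|/\kappa.\]
Hence for some piece $P$, the sets $A_1=A\cap P$ and $B_1=B\cap P^\circ$ satisfy
\begin{equation}\label{onepiece}
Q|A_1|+\kappa\,\alpha(B_1)<6|B_1|.
\end{equation}
Each vertex of $B_1$ has $d$ neighbors in $A_1$, and each vertex of $A_1$ has at most $\alpha(B_1)$ neighbors in $B_1$.

\medskip
\noindent{\bf Case 1}: $|B_1|\ge Qt^2\lambda^8$.

Take a maximal packing of bushes with roots in $A_1$, all other vertices in $B_1$, and exactly $Q\lambda^7$ leaves per child. By Lemma \ref{bush} it has fewer than $2t$ members, so it covers $o(|B_1|)$ vertices. Apply Lemma \ref{hall} with $D=Q\lambda^7$ to the rest of $B_1$. By (\ref{onepiece}), the resulting graph $H'$ has at least $|B_1|/2$ vertices. It sends at least $d|B_1|/2$ edges to $A_1$, of which at most $2t\alpha(B_1)\le12\lambda^3|B_1|$ go to roots. So some other vertex of $A_1$ has at least $d|B_1|/(4|A_1|)\ge dQ/24>5t$ neighbors in $H'$. This contradicts maximality.

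\medskip
\noindent{\bf Case 2}: $|B_1|<Qt^2\lambda^8$.

By (\ref{onepiece}) and $d|B_1|\le|A_1|\alpha(B_1)$, we have $d\kappa/6\le|A_1|\le6t^2\lambda^8$. Apply Lemma \ref{hall} to $G[B_1]$ with $D=\kappa/20$, and let $B_2$ be the remaining vertex set. Then
\[|B_2|\ge|B_1|/2\ge Q|A_1|/12\ge t^2\lambda^{95}.\]
For each $v\in A_1$, give the vertices of $N(v)\cap B_2$ disjoint sets of $D$ neighbors each in $B_2$, and let $S_v$ be the union of these sets. Then $\sum_v|S_v|=m|B_2|$, where $m=dD=t^2/(20\lambda^4)$. Call a pair $v,w\in A_1$ {\em bad} if $|S_v\cap S_w|<|B_2|/\lambda^{50}$, and {\em good} otherwise.

Pick $x\in B_2$ uniformly at random. Let $A_2=\{v:x\in S_v\}$, and let $\beta$ count the bad pairs in $A_2$. We have $\BBE|A_2|=m$ and $\BBE\beta\le|A_1|^2/\lambda^{50}=O(m^2/\lambda^{26})$. So we can fix $x$ with $|A_2|^2-\lambda^{25}\beta\ge m^2/4$. Let $A_3$ be the set of vertices of $A_2$ lying in at most $|A_2|/\lambda^{24}$ of these bad pairs. Then $|A_3|\ge|A_2|/2\ge m/4$.

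Choose a random $t$-subset $Z$ of $A_3$. It contains at most $4t^2/\lambda^{25}$ bad pairs in expectation. A given vertex of $B_2$ has at least $\lambda^4$ neighbors in $Z$ with probability at most
\[{d\choose\lambda^4}\Big(\frac{t}{|A_3|}\Big)^{\lambda^4}\le(80e/\lambda)^{\lambda^4}=o(t^{-C}).\]
So we can fix $Z$ with at most $t^2/\lambda^{24}$ bad pairs, and in which no vertex of $B_2$ has more than $\lambda^4$ neighbors. Greedily give each bad pair of $Z$ its own vertex of $A_2\setminus Z$ which forms good pairs with both members. This yields a $K_t$-subdivision $F$ in the graph of good pairs, with branch vertices $Z$ and at most $t^2$ edges.

For each edge $vw$ of $F$, every $u\in S_v\cap S_w$ determines a walk of length four from $v$ to $w$, with middle vertex $u$ and interior in $B_2$. Thus each edge has at least $t^2\lambda^{45}$ walks. A fixed $u\in B_2$ is the middle vertex of at most $t^2$ walks in total. It is next to an end in at most
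\[D\sum_{v\in N(u)\cap V(F)}\deg_F(v)\le D(\lambda^4t+2d)=O(t^2\lambda)\]
walks. So the interior of each walk meets $O(t^2\lambda)$ others. By Theorem \ref{Hax} we can select one walk for each edge of $F$ so that the interiors are disjoint. This gives a $K_t$-subdivision in $G$, a contradiction.
\end{proof}

\begin{lemma}\label{shrink}
Let $U\subset V(G)$, and let $\mathcal F$ be a family of at most $t^C$ subsets of $U$, each of size at most $M$. Call a set {\em thin} if it meets every member of $\mathcal F$ in at most $M/t^{1/3}$ vertices. Suppose that every $X\subset U$ contains a thin independent set of size at least $|X|/(3k)$, and that every vertex of $U$ has a list of at least $\varepsilon t/2$ colors from $[t]$. Then part of $U$ can be properly colored from the lists with $O(k(\log\lambda)^2)$ colors, leaving at most $M/\lambda^{40}$ uncolored vertices in each member of $\mathcal F$.
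\end{lemma}
\begin{proof}
We first claim that for any nonnegative weights $y$ on $U$, not all zero, there is an independent set $I\subset U$ such that either
\begin{enumerate}
\item[(1)] $y(I)=\Omega(\lambda y(U)/k)$, or
\item[(2)] $y(I)=\Omega(y(U)/(k\log\lambda))$ and $I$ is covered by $O(\lambda)$ thin sets.
\end{enumerate}
Discard the vertices of weight less than $y(U)/(2n)$, and round the other weights down to powers of $2$. The new total weight $Y$ is at least $y(U)/4$. Let $W_j$ be the class of vertices of weight $2^j$. There are $O(\lambda)$ nonempty classes. We may assume that $2^j\alpha(W_j)\le\lambda Y/k$ for all $j$, as otherwise (1) holds.

Let $J=\lceil\log_2(Q\lambda)\rceil$ and $A_j=\bigcup_{i\ge j+J}W_i$. Let $B_j$ be the set of vertices of $W_j$ with at least $t/\lambda$ neighbors in $A_j$. By Lemma \ref{far},
\[\sum_j2^j|B_j|\le2^{1-J}QY+O(\lambda^2\kappa Y/k)=o(Y).\]
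Keep only the sets $W_j\setminus B_j$ with $j$ in one residue class modulo $J$, chosen so that their total weight is at least $Y/(2J)$. In each of them, greedily find $3k$ disjoint thin independent sets, possibly empty, covering at least half of its vertices. Select one of these $3k$ sets at random, independently for each $j$. Then delete each selected vertex which has a selected neighbor of larger weight. A selected vertex is deleted with probability at most $t/(3k\lambda)<1/2$. The remaining set is independent and has expected weight $\Omega(Y/(Jk))$. This gives (2) and proves the claim.

We now color in steps, using a new color each time. Let $x_F$ be the current number of uncolored vertices in $F\in\mathcal F$, and call $F$ {\em active} if $x_F>M/\lambda^{40}$. Put
\[\Phi=\sum_{F\text{ active}}x_F^\lambda,\qquad y(v)=\sum_{F\text{ active},\ v\in F}x_F^{\lambda-1}\]
for uncolored $v$, and give colored vertices weight zero. Then $y(U)=\Phi$. If $\Phi>0$, take a set $I$ of uncolored vertices as in the claim. While $o(t)$ colors have been used, some unused color lies in the lists of a subset $I'\subset I$ with $y(I')\ge\varepsilon y(I)/4$. Give this color to $I'$.

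Write $x=x_F$ and $i=|I'\cap F|$ for an active $F$. We always have $x^\lambda-(x-i)^\lambda\ge ix^{\lambda-1}$. In case (2) we have $i=o(x/\lambda)$, so this difference is at least $\lambda ix^{\lambda-1}/2$. In both cases $\Phi$ decreases by $\Omega(\lambda\Phi/(k\log\lambda))$. Initially $\Phi\le t^CM^\lambda$, and $\Phi>(M/\lambda^{40})^\lambda$ as long as some set is active. So no set is active after $O(k(\log\lambda)^2)$ steps.
\end{proof}

\begin{proofof}{Theorem \ref{small}}
Repeatedly apply Lemma \ref{three} to the remaining graph and remove the set it provides. This exhausts $G$ in $O(\lambda^9)$ rounds.

Let $U$ be the union of the sets of type (ii). Order $U$ by time of removal, breaking ties arbitrarily. Let $\mathcal F$ consist of the sets of later neighbors in $U$ of the vertices of $U$. These have size at most $M=100t$. By the Chernoff bound, $U$ can be split into $\sqrt t$ parts, each meeting every member of $\mathcal F$ in at most $200\sqrt t$ vertices. Every $X\subset U$ has at least $|X|/\sqrt t$ vertices in one part, and these induce average degree at most $400\sqrt t$. By Theorem \ref{AKS}, $X$ contains a thin independent set of size $\Omega(|X|\lambda/t)$. So Lemma \ref{shrink} applies. The vertices of $U$ that it leaves uncolored split greedily into $O(t/\lambda^{40})$ independent sets.

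Next consider the components of the sets of type (iii). From each component remove independent sets of size at least $t^{3/2}$ for as long as possible. There are no edges between components from the same round, so the removed vertices form $O(\lambda^9n_0/t^{3/2})$ independent sets altogether. Now let $\mathcal F$ consist of the remainders of the components, let $U$ be their union, and let $M=n_0$. Every independent set is thin. By Lemma \ref{three}, we may apply Lemma \ref{shrink} with the colors not yet used. Afterwards each remainder has at most $t^2/\lambda^{31}$ uncolored vertices, which span a graph of chromatic number $O(t/\lambda^{15})$. Over all rounds these vertices form $O(t/\lambda^6)$ independent sets.

Including the sets of type (i), all uncolored vertices are now covered by $O(t/\lambda^6)$ independent sets. As long as $o(t)$ colors have been used, some unused color can be given to an $\varepsilon/2$ fraction of any independent set. So each of these sets needs only $O(\lambda)$ new colors. The total number of colors is $O(k(\log\lambda)^2+t/\lambda^5)\le t/(\log t)^{1/5}$.
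\end{proofof}

\section{Proof of Theorem \ref{structure}}

We first exclude large clique minors. The use of Theorem \ref{RS} to turn a minor into a subdivision follows Grohe and Marx \cite{GM}. Our additional task is to make many fans disjoint without losing any of their $t-1$ paths.

\begin{lemma}\label{minor}
A $t$-rooted graph with a $K_{t^{35}}$-minor contains a $K_t$-subdivision.
\end{lemma}
\begin{proof}
Let $T_0$ be as in the definition of $t$-rooted. Keep $h=t^{34}$ branch sets disjoint from $T_0$, and choose one vertex, called a {\em terminal}, in each. For each terminal $z$ fix $t$ walks $(v_0,v_1,\dots)$ with $v_0=z$. Of these, $t-1$ form a fan to $T_0$. The remaining {\em extra walk} has $v_1=v_0=z$ and then visits the whole branch set of $z$ without leaving it.

Call a separation $(A,B)$ {\em small} if $A$ is disjoint from some branch set. Then every branch set meets $B$, so every branch set meeting $A$ meets $A\cap B$. Let $m=t^5$. For an $m$-tuple $Z$ of terminals, let $\hat Z$ be the set of the terms $v_1$ of all walks of its entries. Thus $Z\subset\hat Z\subset N[Z]$ and $|\hat Z|\le mt$. Choose a small separation $(A_Z,B_Z)$ with $\hat Z\subset A_Z$, of minimum order and, subject to this, with $|A_Z|$ minimum. We let the choice depend only on the set of entries. Comparison with $(\hat Z,V(G))$ shows that the order is at most $mt$. So $A_Z$ meets at most $mt$ branch sets. Put $A_Z^\circ=Z\cup(A_Z\setminus B_Z)$.

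Let $Z,Z'$ be independent uniformly random $m$-tuples, with repetitions allowed. We claim that
\begin{equation}\label{apart}
\BBP(A_Z^\circ\cap A_{Z'}\ne\emptyset)\le\eta:=2m^2t/h=2t^{-23}.
\end{equation}
With probability at least $1-\eta$, the tuple $Z$ avoids $A_{Z'}$ and $Z'$ avoids $A_Z$. Then $\hat Z\subset B_{Z'}$ and $\hat Z'\subset B_Z$. So the small separations
\[(A_Z\cap B_{Z'},\,B_Z\cup A_{Z'})\quad\text{and}\quad(A_{Z'}\cap B_Z,\,B_{Z'}\cup A_Z)\]
were candidates for $Z$ and $Z'$ respectively. Their orders have the same sum as the orders of the two chosen separations, so both have minimum order. Minimality of $|A_{Z'}|$ now gives $A_{Z'}\subset B_Z$, proving (\ref{apart}). In particular, any fixed vertex lies in $A_Z^\circ$ with probability at most $\sqrt\eta$.

For a walk $P=(v_0,v_1,\dots)$ of an entry $z$ of $Z$, let $e(P,Z)$ be the least $i\ge1$ with $v_i\in B_Z$, or the last index if there is none. The terms before this index lie in $A_Z^\circ$, and the term at this index lies in $A_Z$. Let $\delta=1/(4mt)$. Let $q(P)\ge1$ be the largest $i$ such that $e(P,Z)\ge i$ with probability at least $\delta$, conditioned on the first entry of $Z$ being $z$.

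Say that an ordered pair $(z,z')$ of terminals {\em clashes} if they have walks $P=(v_i)$ and $P'=(v'_j)$ with $v_i=v'_j$ for some $i<q(P)$ and $j\le q(P')$. Given that the first entries of $Z,Z'$ form such a pair, the event in (\ref{apart}) has probability at least $\delta^2$. So a random pair clashes with probability at most $\eta/\delta^2$. Since
\[mt\delta+m^2\eta/\delta^2+t\sqrt\eta<1,\]
we can fix $Z$ such that $e(P,Z)\le q(P)$ for all walks of its entries, no two entries clash, and $T_0\subset B_Z$. The entries are distinct, since $(z,z)$ always clashes.

Let $T=A_Z\cap B_Z$, and cut each walk $P$ of each entry at the index $e(P,Z)$. Every walk meets $B_Z$ at some positive index, so the shortened walks lie in $A_Z$ and end in $T$. If shortened walks of different entries share a vertex, it occurs in each only as the last term. For $z\in Z$, let $T_z$ be the set of $t-1$ ends of its shortened fan, and let $x_z$ be the end of its shortened extra walk. The vertices $x_z$ are distinct, as they lie in different branch sets.

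Call a vertex {\em popular} if it lies in at least $t^3$ of the sets $T_z$. Let $Y$ consist of $t$ popular vertices, or of all of them if there are fewer. Choose a set $Z^*$ of $t-|Y|$ entries whose sets $T_z\setminus Y$ are disjoint. This can be done greedily, since when $|Y|<t$ each choice excludes at most $t^4$ entries. Our branch vertices will be $Y\cup Z^*$.

We give each branch vertex $t-1$ paths, called {\em legs}. The legs of $z\in Z^*$ are the paths of its shortened fan. For each $a\in Y$, choose $t-1$ entries $z\notin Z^*$ with $a\in T_z$ and
\[x_z\notin Y\cup\bigcup_{z'\in Z^*}T_{z'},\]
using no entry twice overall. This is possible because at most $3t^2$ of the $t^3$ candidates are ever excluded. For each chosen $z$, its fan path to $a$ and its extra walk together contain a path from $a$ to $x_z$. These paths are the legs of $a$.

Legs meet only at their ends, and only in branch vertices. If a leg of $z\in Z^*$ ends at $a\in Y$, use it to join $z$ and $a$. Every other pair of branch vertices can be given two legs of its own, one at each member, ending outside $Y$. It remains to join the ends of these two legs, for all such pairs, by disjoint paths in $G[B_Z]$ with no internal vertex in $T$.

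For this we apply Theorem \ref{RS} to $G[B_Z]$, the set $T$, and the branch sets disjoint from $A_Z$. There are at least $h-mt\ge3|T|/2$ of these. If $(A',B')$ were a separation violating the hypothesis, then $(A_Z\cup A',B')$ would be a small separation of $G$ of order less than $|T|$, contrary to our choice. So the required paths exist.
\end{proof}

\begin{lemma}\label{frag}
Suppose $G$ has no $K_t$-subdivision and no $K_{t^{35}}$-minor. Let $W\subset V(G)$ and $0<\delta<1$. There are a set $Z\subset V(G)$ with $|Z|\le\delta|W|$ and a partition of $W$ into parts of size $(t/\delta)^{O(1)}$, such that any two vertices of $W$ at distance at most two in $G-Z$ lie in the same part. The implicit constant is absolute.
\end{lemma}
\begin{proof}
Let $d=2000t^2/\delta$, and let $Z_1$ be the set of vertices with more than $d$ neighbors in $W$. Theorem \ref{BTKS} gives $d|Z_1|/2\le256t^2(|Z_1|+|W|)$, so $|Z_1|\le\delta|W|/2$.

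Consider the pairs in $W$ with a common neighbor outside $W\cup Z_1$. Let $Y$ be a minimal set outside $W\cup Z_1$ containing a common neighbor of each such pair. Each vertex of $Y$ is the only common neighbor in $Y$ of some pair. Choosing one such pair for each vertex gives a graph on $W$ with $|Y|$ edges, a subdivision of which lies in $G$. Thus $|Y|\le256t^2|W|$.

By Theorem \ref{AST}, deleting a set $Z_2$ of at most $\delta|W|/(2d)$ vertices from $G[W\cup Y]$ leaves components of size $(t/\delta)^{O(1)}$. Partition $W$ according to these components, with the vertices of $Z_2\cap W$ as singletons. Put
\[Z=Z_1\cup(Z_2\cap W)\cup\big(N(Z_2\cap Y)\cap W\big).\]
Then $|Z|\le|Z_1|+d|Z_2|\le\delta|W|$. Take a path of length at most two in $G-Z$ with ends in $W$. If it has a middle vertex outside $W$, replace that vertex by a common neighbor in $Y$. This neighbor is not in $Z_2$, because the ends are not in $Z$. In all cases the ends lie in one component of $G[W\cup Y]-Z_2$.
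\end{proof}

\begin{proofof}{Theorem \ref{structure}}
By Lemma \ref{minor}, $G$ has no $K_{t^{35}}$-minor. Let $V=V(G)\setminus S$ and $K=t^{10}$. Given $\ell:V\to[0,\infty)$, put $y(v)=K^{\ell(v)}$. We construct a function $b_\ell$ for Lemma \ref{fixed}.

For an integer $i\ge0$, let $A_i=\{v\in V:\ell(v)\ge i+1.9\}$. An {\em $i$-obstruction} is a connected set of at most $t+1$ vertices of $V$, all with $\ell(v)\le i+1.1$, which has at least $t$ neighbors in $S\cup A_i$. Since $|S|<t$, there is none if $A_i$ is empty. Take a maximal family of disjoint $i$-obstructions. We bound its size by a greedy argument from \cite{EKKOS} (see also \cite{LL}). Assign to each member in turn a previously unassigned pair of its neighbors in $S\cup A_i$. The assigned pairs always form a graph with a subdivision in $G$. This graph contains no $K_t$, so the process never gets stuck. By Theorem \ref{BTKS}, the family has at most $256t^3|A_i|$ members. The union $Z_0$ of all these families therefore satisfies
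\[y(Z_0)\le\sum_i256t^3(t+1)K^{i+1.1}|A_i|=O(t^4K^{-0.8})y(V)=O(t^{-4})y(V).\]

Next let $M\ge1$ and $\delta=1/(30K^4M)$. For each $i\ge0$, apply Lemma \ref{frag} to the graph induced by $\{v\in V:\ell(v)\le i+2\}$ and the set $W_i=\{v\in V:|\ell(v)-i|\le2\}$. This gives a partition $\mathcal P_i(M)$ of $W_i$ into parts of size at most $s(M)=(tM)^{O(1)}$, a bound which does not depend on $\ell$. The union $Z(M)$ of the exceptional sets satisfies
\[y(Z(M))\le\sum_i\delta K^4y(W_i)\le5\delta K^4y(V)=y(V)/(6M).\]
Set $M_1=6$, $\Delta=2s(M_1)$ and $M_2=3t\Delta$, and define
\[b_\ell=t^2\mathbf 1_{Z_0}+M_1\mathbf 1_{Z(M_1)}+M_2\mathbf 1_{Z(M_2)}.\]
The hypothesis of Lemma \ref{fixed} holds. We obtain $\ell^*$ and a random $\ell$ within $0.1$ of it, such that each vertex lies in $Z_0$ with probability at most $t^{-2}$, and in $Z(M_j)$ with probability at most $1/M_j$. Define the levels by $V_i=\{v:i\le\ell^*(v)<i+1\}$.

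Suppose that (a) fails for $v\in V_i$. Then $v$ and at most $t$ of its neighbors in $V_0\cup\dots\cup V_i$ form a set with at least $t$ neighbors in $U_{i+2}$. This set is an $i$-obstruction for every value of $\ell$, so it always meets $Z_0$. But it does so with probability at most $(t+1)/t^2$. Hence (a) holds.

Finally, fix $i$, and let $E_v=R(v)\cap V_i$ for $v\in V_{i-1}\cup V_i$, where $V_{-1}=\emptyset$. If $w\in E_v$, then $v$ and $w$ always lie in $W_i$, and they are joined by a path with at most three vertices in $V_0\cup\dots\cup V_i$. So they lie in different parts of $\mathcal P_i(M_j)$ with probability at most $3/M_j$.

For $j=1$ this probability is at most $1/2$. Since parts have size at most $s(M_1)$, taking expectations shows that $|E_v|\le\Delta$ and that each $w$ lies in at most $\Delta$ sets $E_v$. For $j=2$, the expected number of vertices of $E_v$ outside the part of $v$ is then at most $3\Delta/M_2=1/t$. The number of parts splitting $E_v$ is at most twice the number of these vertices. So Lemma \ref{round}, with an absolute constant $a$, applies to the restriction of $\mathcal P_i(M_2)$ to $V_i$ and the nonempty sets $E_v$. Take the resulting parts as the clusters of $V_i$. They have size at most $t^a$, and (b) holds with $C=8a+4$.
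\end{proofof}

\section{Concluding Remarks}

We have shown that Haj\'os' conjecture holds for triangle-free graphs of chromatic number at least $t_0$, and that any precoloring of $t-2$ vertices can be extended in the corresponding coloring statement. Our constant $t_0$ is very large, and the argument says nothing about smaller chromatic numbers. It would be interesting to settle these remaining cases.

For large chromatic number, the examples of Dvo\v{r}\'ak and Kawarabayashi may well be asymptotically extremal.

\begin{conjecture}
Every triangle-free graph $G$ with $\sigma(G)<t$ satisfies $\chi(G)\le(1/2+o(1))t$.
\end{conjecture}

One obstacle is the first step of our proof. With fewer than $t-1$ colors, a minimal counterexample need not be $t$-rooted, and so it may contain arbitrarily large clique minors.

Finally, we have not tried to optimize the exponent $1/5$ in Theorem \ref{small}. We expect that triangle-free graphs of polynomial order with no $K_t$-subdivision have chromatic number $O(t/\sqrt{\log t})$, which would match the Ramsey graphs of \cite{Ki}.

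\begin{thebibliography}{99}
\small
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, A note on Ramsey numbers, {\em J. Combin. Theory Ser. A} 29 (1980), 354--360.
\bibitem{AST} N. Alon, P. Seymour and R. Thomas, A separator theorem for nonplanar graphs, {\em J. Amer. Math. Soc.} 3 (1990), 801--808.
\bibitem{BF} J. Beck and T. Fiala, ``Integer-making'' theorems, {\em Discrete Appl. Math.} 3 (1981), 1--8.
\bibitem{BY} A. Bernshteyn and J. Yu, Large-scale geometry of Borel graphs of polynomial growth, arXiv:2302.04727.
\bibitem{BT} B. Bollob\'as and A. Thomason, Proof of a conjecture of Mader, Erd\H{o}s and Hajnal on topological complete subgraphs, {\em European J. Combin.} 19 (1998), 883--887.
\bibitem{BFSSZ} D. Brada\v{c}, J. Fox, R. Steiner, B. Sudakov and S. Zhang, Coloring small locally sparse degenerate graphs and related problems, arXiv:2601.15245.
\bibitem{BM} M. Buci\'c and R. Montgomery, Towards the Erd\H{o}s--Gallai cycle decomposition conjecture, {\em Adv. Math.} 437 (2024).
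\bibitem{Ca} P. Catlin, Haj\'os' graph-coloring conjecture: variations and counterexamples, {\em J. Combin. Theory Ser. B} 26 (1979), 268--274.
\bibitem{DP} M. Delcourt and L. Postle, Reducing linear Hadwiger's conjecture to coloring small graphs, {\em J. Amer. Math. Soc.} 38 (2025), 481--507.
\bibitem{Di} G. Dirac, A property of 4-chromatic graphs and some remarks on critical graphs, {\em J. London Math. Soc.} 27 (1952), 85--92.
\bibitem{DK} Z. Dvo\v{r}\'ak and K. Kawarabayashi, Triangle-free graphs of tree-width $t$ are $\lceil(t+3)/2\rceil$-colorable, arXiv:1706.00337.
\bibitem{EKKOS} K. Edwards, D. Y. Kang, J. Kim, S. Oum and P. Seymour, A relative of Hadwiger's conjecture, {\em SIAM J. Discrete Math.} 29 (2015), 2385--2388.
\bibitem{EF} P. Erd\H{o}s and S. Fajtlowicz, On the conjecture of Haj\'os, {\em Combinatorica} 1 (1981), 141--143.
\bibitem{FLS} J. Fox, C. Lee and B. Sudakov, Chromatic number, clique subdivisions, and the conjectures of Haj\'os and Erd\H{o}s--Fajtlowicz, {\em Combinatorica} 33 (2013), 181--197.
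\bibitem{GM} M. Grohe and D. Marx, Structure theorem and isomorphism test for graphs with excluded topological subgraphs, {\em SIAM J. Comput.} 44 (2015), 114--159.
\bibitem{Ha} P. Haxell, A note on vertex list colouring, {\em Combin. Probab. Comput.} 10 (2001), 345--347.
\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson, Expander graphs and their applications, {\em Bull. Amer. Math. Soc.} 43 (2006), 439--561.
\bibitem{IKKL} S. Im, J. Kim, Y. Kim and H. Liu, Crux, space constraints and subdivisions, arXiv:2207.06653.
\bibitem{Ki} J. H. Kim, The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$, {\em Random Structures Algorithms} 7 (1995), 173--207.
\bibitem{KS} J. Koml\'os and E. Szemer\'edi, Topological cliques in graphs II, {\em Combin. Probab. Comput.} 5 (1996), 79--90.
\bibitem{KL} R. Krauthgamer and J. R. Lee, The intrinsic dimensionality of graphs, {\em Combinatorica} 27 (2007), 551--585.
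\bibitem{KO1} D. K\"uhn and D. Osthus, Topological minors in graphs of large girth, {\em J. Combin. Theory Ser. B} 86 (2002), 364--380.
\bibitem{KO2} D. K\"uhn and D. Osthus, Improved bounds for topological cliques in graphs of large girth, {\em SIAM J. Discrete Math.} 20 (2006), 62--78.
\bibitem{LL} C.-H. Liu and J. Luo, Chromatic number of graphs excluding a subdivision of a complete graph, arXiv:2612.15250.
\bibitem{LW} C.-H. Liu and D. R. Wood, Clustered variants of Haj\'os' conjecture, arXiv:1908.05597.
\bibitem{LM} H. Liu and R. Montgomery, A proof of Mader's conjecture on large clique subdivisions in $C_4$-free graphs, {\em J. London Math. Soc.} 95 (2017), 203--222.
\bibitem{RS} N. Robertson and P. Seymour, Graph minors XIII. The disjoint paths problem, {\em J. Combin. Theory Ser. B} 63 (1995), 65--110.
\bibitem{Sp} J. Spencer, Asymptotic lower bounds for Ramsey functions, {\em Discrete Math.} 20 (1977), 69--76.
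\bibitem{Th} C. Thomassen, Some remarks on Haj\'os' conjecture, {\em J. Combin. Theory Ser. B} 93 (2005), 95--105.
\end{thebibliography}

\end{document}
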